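\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}{Example}

\newcommand{\D}{\mathbb{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Zeros of derivatives in discs and angles]{The conjectures of Gol'dberg and Mues in the disc, and Borel directions of higher derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By Yamanoi's solution of the conjectures of Gol'dberg and Mues, the distinct poles of a function meromorphic in the plane are controlled by the zeros of any derivative of order at least two. This phenomenon is shown to be local, with an error term given by an arbitrarily small power of the area integral of a logarithmic derivative. Both conjectures follow in the unit disc when the characteristic exceeds $(\log\frac1{1-r})^p$ for some $p>1$; the defect relation fails for $p=1$. Valiron's question on common Borel directions is answered for higher derivatives: if $f$ is meromorphic of finite positive order, then $f,f'',f''',\dotsc$ have a common Borel direction, and so do $f',f'',f''',\dotsc$.
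\end{abstract}

\maketitle

\section{Introduction}

The poles of a meromorphic function tend to produce zeros of its derivatives, from the second derivative on. For $f$ transcendental and meromorphic in the complex plane $\C$, Gol'dberg conjectured that
\begin{equation}\label{eq:gold}
  \ol N(r,f)\le N\big(r,1/f^{(k)}\big)+o\big(T(r,f)\big),\quad k\ge2,
\end{equation}
outside an exceptional set of radii, and Mues \cite{Mu} that
\begin{equation}\label{eq:mues}
  \sum_{a\in\C}\delta\big(a,f^{(j)}\big)\le1,\quad j\ge1.
\end{equation}
Wronskian methods give \eqref{eq:gold} when all poles are simple \cite{FW}, and \eqref{eq:mues} with $(2j+2)/(2j+1)$ in place of $1$ \cite{I,Y1}. Langley \cite{L} proved that a function of finite order has finitely many poles if its second derivative has finitely many zeros. Both conjectures were settled by Yamanoi \cite{Ya}, who obtained the factor $k-1$ on the left of \eqref{eq:gold}.

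These results compare totals over large discs, and do not locate the zeros. Our aim is to show that the zeros lie where the poles are. This gives access to two problems which, as far as we know, have been open: whether \eqref{eq:gold} and \eqref{eq:mues} hold in the unit disc $\D$, and whether a meromorphic function shares a Borel direction with its higher derivatives.

The underlying idea is taken from the work of Chyzhykov, Gr\"ohn, Heittokangas and R\"atty\"a on linear differential equations \cite{CGHR}. There a logarithmic derivative is measured by its area integral, which can be estimated on arbitrary annuli, in the disc and in the plane alike, with no exceptional set. We use it as follows. The area integral of $|f^{(k+1)}/f^{(k)}|$ bounds the variation of $\log|f^{(k)}|$ along most segments. Hence, after normalization, $\log|f^{(k)}|$ is the lower envelope of the functions $\log|f-Q|$, where $Q$ runs through Taylor polynomials of $f$. The envelope of any two of these is governed by the second main theorem for three values, and a theorem of Eremenko, Fuglede and Sodin \cite{EFS} leads from pairs to the whole family. An induction on scales then reduces the error to a small power of the area integral.

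The plan of comparing $f$ with many polynomials while counting its poles without multiplicity is Yamanoi's. He carries it out by means of holomorphic motions and Teichm\"uller theory, which are not needed here. Limits of normalized logarithms were introduced into the subject in \cite{AB}, and our use of them follows \cite{E,ES}.

Section~\ref{sec:results} contains the results on value distribution, and Section~\ref{sec:local} the local estimate behind them. The latter is proved in Section~\ref{sec:plocal}, and the former in Sections~\ref{sec:pglobal} and~\ref{sec:pborel}.

\section{Results on value distribution}\label{sec:results}

We use the notation of \cite{H}. The characteristic is taken in the Ahlfors--Shimizu form, so that it is non-negative. The first result covers the finite disc and the plane, and involves no exceptional set.

\begin{theorem}\label{thm:global}
Let $0<r_0<R\le\infty$, $k\ge2$ and $\eps>0$. If $f$ is meromorphic in $D(0,R)$ and $f^{(k)}\not\equiv0$, then there is a constant $C$ such that
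\begin{equation*}
\begin{split}
  (k-1)\ol N(r,f)&\le N\big(r,1/f^{(k)}\big)+\eps N(r,f)\\
  &\quad+C\big(2+T(s,f^{(k)})\big)^{\eps}\left(\log\frac{es}{s-r}+(\log^+r)^2\right)
\end{split}
\end{equation*}
whenever $r_0\le r<s<R$.
\end{theorem}

For $R=\infty$, Theorem~\ref{thm:global} compares with \cite{Ya} as follows.

(a) The error term in \cite{Ya} is $\eps T(r,f)$, outside a set of logarithmic density zero. If $T(r,f)\ge(\log r)^p$ for some $p>2$ and all large $r$, then Theorem~\ref{thm:global} and Borel's lemma reduce this set to one of finite length.

(b) If $f$ is of finite order, then $s=2r$ gives the error term $\eps N(r,f)+O(r^\eps)$ for all large $r$. This is informative even when the poles are negligible compared with $T(r,f)$. For example, if their multiplicities are bounded, then their exponent of convergence is at most that of the zeros of $f''$.

(c) Yamanoi's theorem also covers functions of slower growth, and contains a further ramification term. We do not recover these features.

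\medskip

For $R=1$ we obtain the disc versions of the two conjectures.

\begin{corollary}\label{cor:disc}
Let $f$ be meromorphic in $\D$.
\begin{enumerate}
\item[\rm(i)] If $k\ge2$, $f^{(k)}\not\equiv0$ and $\eps>0$, then
\begin{equation*}
  (k-1)\ol N(r,f)\le N\big(r,1/f^{(k)}\big)+\eps T(r,f)+O\bigg(\Big(\log\frac1{1-r}\Big)^{1+\eps}\bigg)
\end{equation*}
as $r\to1^-$ outside a set $E$ with $\int_E dr/(1-r)<\infty$.
\item[\rm(ii)] The defect relation \eqref{eq:mues} holds for every $j\ge1$ such that
\begin{equation}\label{eq:logorder}
  \limsup_{r\to1^-}\frac{\log T(r,f^{(j)})}{\log\log\frac1{1-r}}>1.
\end{equation}
\end{enumerate}
\end{corollary}

The threshold in \eqref{eq:logorder} is best possible. Indeed, a universal covering map $\D\to\C\setminus\{0,1,2\}$ is the $j$th derivative of an analytic function, has three finite values of deficiency one, and has characteristic comparable to $\log\frac1{1-r}$; see \cite{N}. We do not decide the borderline case in which the limit superior equals one but $T(r,f^{(j)})/\log\frac1{1-r}$ is unbounded.

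We turn to angles. Let $f$ be meromorphic in $\C$ of order $\rho\in(0,\infty)$. The ray $\arg z=\theta$ is a Borel direction of $f$ if, for all $a\in\widehat\C$ with at most two exceptions, the $a$-points of $f$ in every angle about this ray have exponent of convergence $\rho$. Valiron \cite{V} proved in 1928 that such rays exist, and asked whether $f$ and its derivatives have one in common. Milloux \cite{Mi} proved this for entire functions, and Zhang \cite{Z} for functions with a Borel exceptional value; see also \cite{Y2}. Chuang \cite{C} gave a sufficient condition in terms of the set where $|f|$ is not too large. He also reports a theorem of Zhu, by which each Borel direction of $f$ is one of $f'$, $(zf)'$ or $((z+1)f)'$. The first two parts of the next result need no additional hypothesis.

\begin{theorem}\label{thm:borel}
Let $f$ be meromorphic in $\C$ and of finite positive order. Then
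\begin{enumerate}
\item[\rm(i)] $f$ and all $f^{(k)}$, $k\ge2$, have a common Borel direction;
\item[\rm(ii)] all $f^{(k)}$, $k\ge1$, have a common Borel direction;
\item[\rm(iii)] if $\ol N(r,f)=o(T(r,f))$, then all $f^{(k)}$, $k\ge0$, have a common Borel direction.
\end{enumerate}
\end{theorem}

Thus Valiron's question has a positive answer for every family of derivatives that does not contain both $f$ and $f'$. By (ii), applied to a primitive, this restriction can be dropped if all residues of $f$ vanish. We make no claim about the pair $f,f'$ in general, since the proof depends on the factor $k-1$ being positive. For order zero, Chern \cite{Ch} has shown that this pair need not have a common Borel direction.

\section{Results on zeros near poles}\label{sec:local}

For $D=D(a,t)$ write $cD=D(a,ct)$. Let $\LL(D)$ consist of the non-negative functions on $\C$ which vanish outside $\frac14D$ and have Lipschitz constant at most $1/t$. We denote by $n(\phi,g)$ and $\ol n(\phi,g)$ the sums of a function $\phi$ over the poles of $g$, with and without multiplicity, and by $n(X,g)$ the number of poles in a set $X$. Put
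\begin{equation*}
  V(D,g)=\frac1t\int_D\left|\frac{g'}{g}\right|dm+n(D,g)+n(D,1/g),
\end{equation*}
where $m$ is the area measure. This quantity is invariant under affine changes of the variable.

\begin{theorem}\label{thm:local}
Let $k\ge2$ and $0<\eps<1$. There is a constant $C=C(k,\eps)$ such that
\begin{equation*}
  (k-1)\,\ol n(\psi^3,f)\le n\big(\psi^3,1/f^{(k)}\big)+\eps\,n(\psi^3,f)+C\big(1+V(D,f^{(k)})\big)^\eps
\end{equation*}
for every disc $D$, every $\psi\in\LL(D)$, and every $f$ which is meromorphic in a neighbourhood of $\ol D$ and satisfies $f^{(k)}\not\equiv0$.
\end{theorem}

In the applications the last term is controlled by \cite[Theorem~5]{CGHR}: if $g\not\equiv0$ is meromorphic in $D(0,R)$ and $r_0\le\varrho<R$, then
\begin{equation}\label{eq:cghr}
  \int_{r_1<|z|<r_2}\left|\frac{g'}{g}\right|dm\lesssim\varrho\,\log\frac{e(\varrho-r_1)}{\varrho-r_2}\,\big(T(\varrho,g)+1\big),\quad0\le r_1<r_2<\varrho,
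\end{equation}
with a constant depending only on $g$ and $r_0>0$. Two examples indicate the limits of Theorem~\ref{thm:local}.

\begin{example}
If $f(z)=\tan z$, then $f^{(k)}=(1+f^2)\,p(f)$, where $p$ is a polynomial of degree $k-1$. Each period strip contains one pole of $f$ and at most $k-1$ zeros of $f^{(k)}$. Taking large discs, we see that the factor $k-1$ cannot be increased.
\end{example}

\begin{example}
Given distinct points $a_1,\dotsc,a_q$, choose a polynomial $E$ by Hermite interpolation so that $h(z)=e^{E(z)}\prod_i(z-a_i)^{-k-1}$ has the form $c_i(z-a_i)^{-k-1}+O(1)$ near each $a_i$. Then $h$ is zero-free, and is the $k$th derivative of a function with simple poles at $a_1,\dotsc,a_q$. Hence the last term cannot be replaced by a constant.
\end{example}

\section{Proof of Theorem~\ref{thm:local}}\label{sec:plocal}

Throughout this section $h=f^{(k)}$, constants may depend on $k$, and
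\begin{equation*}
  G(\phi)=(k-1)\,\ol n(\phi,f)-n(\phi,1/h).
\end{equation*}
If $\phi$ vanishes outside $D$, then $|G(\phi)|\le\|\phi\|_\infty\big(n(D,h)+n(D,1/h)\big)$. We begin with three elementary facts.

First, in $D=D(a,t)$ write
\begin{equation}\label{eq:dec}
  \frac{g'(z)}{g(z)}=\sum_c\frac{\pm1}{z-c}+H(z),
\end{equation}
where $c$ runs through the zeros and poles of $g$ in $D$, and $H$ is analytic. The integral of $|z-c|^{-1}$ over any disc of radius $t'$ is at most $2\pi t'$. Hence $\int_D|H|\,dm\lesssim tV(D,g)$, and $|H|\lesssim V(D,g)/t$ in $\frac78D$. Consequently, with an absolute constant $C_0\ge1$,
\begin{equation}\label{eq:mono}
  V(D',g)\le C_0V(D,g)\ \text{ for }D'\subset\tfrac78D,\qquad
  \|g'/g\|_{L^{3/2}(\frac78\D)}\lesssim V(\D,g).
\end{equation}

Second, if $B$ is bounded and convex and $u\ge0$, then
\begin{equation}\label{eq:seg}
  \int_B\int_B\bigg(\int_{[x,y]}u\,|dz|\bigg)dm(y)\,dm(x)\le4\,m(B)\diam B\int_Bu\,dm.
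\end{equation}
To see this, put $z=x+s(y-x)$, and integrate first in $y$ if $s\ge1/2$ and first in $x$ otherwise. Let $Q_x$ be the Taylor polynomial of $f$ of degree $k-1$ at $x$. We shall combine \eqref{eq:seg} with the bound
\begin{equation}\label{eq:taylor}
  |f(y)-Q_x(y)|\le2\max_{[x,y]}|h|,
\end{equation}
valid when $[x,y]\subset\D$ contains no poles.

Third, let $X$ be compact and let $\tau:X\to(0,\infty)$ be $1$-Lipschitz. Choose discs $D_i=D(z_i,\tau(z_i))$, $z_i\in X$, such that the discs $\frac1{100}D_i$ form a maximal disjoint family. Then the discs $\frac1{20}D_i$ cover $X$. Normalizing bump functions gives smooth $\chi_i\ge0$, supported in $\frac14D_i$, such that $\sum\chi_i^3\le1$ with equality on $X$, and $|\nabla^j\chi_i|\lesssim\tau(z_i)^{-j}$ for $j=1,2$. We call $(D_i,\chi_i)$ a \emph{partition of $X$ at scale $\tau$}.

\subsection*{Limit functions}
Let $V_l\to\infty$. A sequence $g=(g_l)$ of meromorphic functions in a domain $\Omega$ is called \emph{moderate} if
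\begin{equation*}
  \int_K\log^+|g_l|\,dm+n(K,g_l)=O(V_l)
\end{equation*}
for every compact $K\subset\Omega$. We write $Z[g]$, $P[g]$ and $\ol P[g]$ for the weak limits of the counting measures of the zeros, the poles and the distinct poles of $g_l$, divided by $V_l$. Only countably many sequences occur in any argument, and we pass to a diagonal subsequence without further mention. Put $\mu[u]=\Delta u/(2\pi)$. The following lemma is essentially known \cite{AB,E,ES}.

\begin{lemma}\label{lem:lim}
If $g$ is moderate, then the following hold along a subsequence.
\begin{enumerate}
\item[\rm(i)] The functions $V_l^{-1}\log|g_l|$ tend almost everywhere to a limit $U[g]$. Either $U[g]\equiv-\infty$, or the convergence holds in $L^1_{\rm loc}$. In the latter case $\mu[U[g]]=Z[g]-P[g]$, the functions $V_l^{-1}g_l'/g_l$ are bounded in $L^{3/2}_{\rm loc}$, and $U[g]\in W^{1,3/2}_{\rm loc}$.
\item[\rm(ii)] The sequence $g'$ is moderate, $U[g']\le U[g]$, and $\nabla U[g]=0$ almost everywhere on $\{U[g']<U[g]\}$.
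\item[\rm(iii)] The measures $(\pi V_l)^{-1}|g_l'|^2(1+|g_l|^2)^{-2}dm$ tend weakly to
\begin{equation*}
  A[g]=\mu\big[U[g]^+\big]+P[g].
\end{equation*}
If $a_1,a_2,a_3\in\widehat\C$ are distinct, and the normalized counting measures of the distinct $a_i$-points tend weakly to $\sigma_i$, then $A[g]\le\sigma_1+\sigma_2+\sigma_3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) In a subdomain $\Omega'\Subset\Omega$, add to $V_l^{-1}\log|g_l|$ the sum $V_l^{-1}\sum\log|z-b|$ over the poles in $\Omega'$. These sums are precompact in $L^1(\Omega')$, and the resulting functions are subharmonic and locally bounded above. The alternative and the formula for the charge follow from \cite[Theorem~4.1.9]{Ho}. In the finite case, $\log|g_l|$ is locally the sum of $O(V_l)$ terms $\pm\log|z-c|$ and a harmonic function with $L^1$-norm $O(V_l)$. This gives the $L^{3/2}$-bound, and hence weak convergence of the gradients.

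(ii) Let $U[g]\not\equiv-\infty$. By (i) and Jensen's inequality, $\int_K\log^+|g_l'/g_l|\,dm=O(\log V_l)$, which gives the first two assertions. On $\{U[g']<U[g]\}$ we have $V_l^{-1}g_l'/g_l\to0$ almost everywhere, so the weak limit of the gradients vanishes there. If $U[g]\equiv-\infty$, apply the finite case to $1+e^{cV_l}g_l$. This shows that $g'$ is moderate and $U[g']\le-c$ for every $c>0$.

(iii) The functions $(2V_l)^{-1}\log(1+|g_l|^2)$ tend to $U[g]^+$ in $L^1_{\rm loc}$, and taking Laplacians gives the first assertion. By Ahlfors' second fundamental theorem \cite[Chapter~5]{H}, the normalized spherical area of the image of $D(a,t)$ is at most the number of distinct $a_1$-, $a_2$- and $a_3$-points in this disc, plus a fixed multiple of the spherical length $L_l(t)$ of the image of its boundary. The Cauchy--Schwarz inequality gives $\int_{t_1}^{t_2}L_l(t)\,dt=O(V_l^{1/2})$. Hence the asserted inequality holds on all closed discs in $\Omega$, and so on all Borel sets by differentiation of measures.
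\end{proof}

We also need the following form of the theorem on lower envelopes. No continuity is assumed in it.

\begin{theorem}[Eremenko, Fuglede and Sodin \cite{EFS}]\label{thm:efs}
Let $s_1,\dotsc,s_q$ be subharmonic in a plane domain. If $\min\{s_i,s_j\}$ is subharmonic for all $i$ and $j$, then $\min\{s_1,\dotsc,s_q\}$ is subharmonic.
\end{theorem}

\subsection*{A weak form of the estimate}
In the next three lemmas, $f$ is as in Theorem~\ref{thm:local}, and the constants do not depend on $f$ or on the disc.

\begin{lemma}\label{lem:weak}
For each $\eta>0$ there is $C(\eta)$ such that $G(\phi)\le\eta V(D,h)+C(\eta)$ for all $\phi\in\LL(D)$.
\end{lemma}

\begin{proof}
We may take $D=\D$. If the lemma fails, there are $f_l$ and $\phi_l\in\LL(\D)$ with $G(\phi_l)>\eta V_l+l$, where $V_l=V(\D,h_l)$. Then $V_l\to\infty$, and we may assume that $\phi_l$ converges uniformly. Put $\nu=P[f]$ and $\ol\nu=\ol P[f]$. To reach a contradiction it suffices to prove that
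\begin{equation}\label{eq:meas}
  Z[h]\ge(k-1)\ol\nu\quad\text{in }\tfrac12\D.
\end{equation}
Multiply $f_l$ by a constant so that $\int_\D\log|h_l|\,dm=0$. By Poincar\'e's inequality, $\int_\D\big|\log|h_l|\big|\,dm\lesssim V_l$. Thus $h$ is moderate, and $v=U[h]\not\equiv-\infty$.

Let $d_l(x,y)=\int_{[x,y]}|h_l'/h_l|\,|dz|$, and let $B\subset\D$ be a dyadic square. By \eqref{eq:seg} for $B$ and for $\D$, and by Chebyshev's inequality, there is $x_l\in B$, not a pole, such that
\begin{equation*}
  \int_Bd_l(x_l,y)\,dm(y)\le12\diam B\int_B\left|\frac{h_l'}{h_l}\right|dm,\qquad
  \int_\D d_l(x_l,y)\,dm(y)\le C_BV_l.
\end{equation*}
Put $F_{B,l}=f_l-Q_{x_l}$. By \eqref{eq:taylor},
\begin{equation*}
  \log|F_{B,l}(y)|\le\log|h_l(y)|+d_l(x_l,y)+\log2
\end{equation*}
for almost all $y$. Hence $F_B$ is moderate, and $U_B=U[F_B]\ge v$ by Lemma~\ref{lem:lim}(ii). Summing over the squares of a fixed diameter $\delta$ and letting $l\to\infty$, we get $\sum_B\int_B(U_B-v)\,dm\le12\delta$. Therefore
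\begin{equation}\label{eq:env}
  v=\inf_BU_B\quad\text{almost everywhere in }\D.
\end{equation}

Next we show that any two squares satisfy
\begin{equation}\label{eq:pair}
  \mu\big[\min\{U_B,U_{B'}\}\big]\ge-\nu-\ol\nu.
\end{equation}
The differences $p_l=F_{B,l}-F_{B',l}$ are polynomials of degree less than $k$, so $U[p]$ is a constant $c\in[-\infty,\infty)$. If $c=-\infty$, then $U_B=U_{B'}$, and \eqref{eq:pair} follows from $\mu[U_B]\ge-\nu$. Otherwise let $g_l=F_{B,l}/p_l$. Then $U[g]=U_B-c$, $U[g-1]=U_{B'}-c$, $P[g]=\nu$ and $\ol P[g]=\ol\nu$. Since $\max\{U[g],U[g-1]\}=U[g]^+$, we have
\begin{equation*}
  \min\{U_B,U_{B'}\}=c+U[g]+U[g-1]-U[g]^+.
\end{equation*}
The charge of this function is $Z[g]+Z[g-1]-A[g]-\nu$. Now \eqref{eq:pair} follows from Lemma~\ref{lem:lim}(iii) with the values $0,1,\infty$.

Let $u$ be a subharmonic function in $\frac12\D$ with $\mu[u]=\nu+\ol\nu$, and let $s_B$ be the subharmonic representative of $U_B+u$. By \eqref{eq:pair}, $\min\{s_B,s_{B'}\}$ agrees almost everywhere with a subharmonic function $s$. It agrees with $s$ everywhere, because the relations $s\le s_B$ and $s+\max\{s_B,s_{B'}\}=s_B+s_{B'}$ between subharmonic functions extend to all points. By Theorem~\ref{thm:efs}, the minimum of finitely many $s_B$ is subharmonic. By \eqref{eq:env}, $v+u$ is a decreasing limit of such minima, so $\mu[v]\ge-\nu-\ol\nu$. As $\mu[v]=Z[h]-\nu-k\ol\nu$, this is \eqref{eq:meas}.
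\end{proof}

\subsection*{Removal of a polynomial part}
We next show that a polynomial part of $h'/h$ contributes only logarithmically to the error. The basic case is that of a dominant, nearly constant part.

\begin{lemma}\label{lem:large}
Let $h=ge^E$, where $E$ is a polynomial such that $|E'-\lambda|\le\lambda/10$ in $\D$ for some $\lambda\ge2$. Suppose that $V(\D,g)\le W\le\lambda$. If $\phi\ge0$ is smooth and vanishes outside $\frac14\D$, then
\begin{equation*}
  G(\phi)\lesssim\|\Delta\phi\|_\infty\big(W^{3/2}\lambda^{-1/2}+\log\lambda\big).
\end{equation*}
\end{lemma}

\begin{proof}
Let $u=(|g'/g|-\lambda/2)^+$. By \eqref{eq:mono}, $\int_{\frac78\D}u\,dm\lesssim W^{3/2}\lambda^{-1/2}$. If $x\in D(-\frac34,\frac18)$ and $y\in\frac13\D$, then $|\arg(y-x)|<\pi/4$. Thus $\operatorname{Re}E$ increases at rate at least $\lambda/2$ along the segment from $x$ to $y$, and the derivative of $\log|h|$ along it is at least $-u$. By \eqref{eq:seg} and \eqref{eq:taylor} we can choose $x$ so that $F=f-Q_x$ satisfies
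\begin{equation}\label{eq:up}
  \int_{\frac13\D}\log^+|F/h|\,dm\lesssim1+W^{3/2}\lambda^{-1/2}.
\end{equation}

Normalize $f$ so that $\int_\D\log|h|\,dm=0$. Since $V(\D,h)\lesssim\lambda$ and $F^{(k)}=h$, we obtain
\begin{equation}\label{eq:hyp}
  \int_{\frac13\D}\Big(\log^+|F|+\big|\log|F^{(k)}|\big|\Big)\,dm+n(\tfrac13\D,F)\lesssim\lambda.
\end{equation}
This implies $\int_{\frac14\D}|F^{(j+1)}/F^{(j)}|\,dm\lesssim\lambda$ for $0\le j<k$. Otherwise there would be $F_l$ and $\lambda_l$ satisfying \eqref{eq:hyp}, for which one of these integrals exceeds $l^2\lambda_l$. With $V_l=l\lambda_l$, Lemma~\ref{lem:lim} gives $U[F^{(j)}]\ge U[F^{(k)}]=0$, and then shows that the integrals are $O(V_l)$, a contradiction. By Jensen's inequality,
\begin{equation}\label{eq:down}
  \int_{\frac14\D}\log^+|h/F|\,dm\lesssim\log\lambda.
\end{equation}
The assertion follows from \eqref{eq:up}, \eqref{eq:down} and
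\begin{equation*}
  \frac1{2\pi}\int\log|F/h|\,\Delta\phi\,dm=n(\phi,1/F)+k\,\ol n(\phi,f)-n(\phi,1/h)\ge G(\phi).\qedhere
\end{equation*}
\end{proof}

For an integer $d\ge0$ and a disc $D$ of radius $t$, define
\begin{equation*}
  W(D)=\min_{\deg p\le d}\,\frac1t\int_D\left|\frac{h'}{h}-p\right|dm+n(D,h)+n(D,1/h).
\end{equation*}
If $p$ is extremal and $E'=p$, then $W(D)=V(D,he^{-E})$. Hence $W(D')\le C_0W(D)$ for $D'\subset\frac78D$. Note also that $W(D)\le V(D,h)$, and that $h$ has no zeros or poles in $D$ if $W(D)<1$.

\begin{lemma}\label{lem:poly}
For each $\eta>0$ there is $C(\eta,d)$ such that
\begin{equation*}
  G(\phi)\le\eta W(D)+C(\eta,d)\log^2\big(2+V(D,h)\big),\quad\phi\in\LL(D).
\end{equation*}
\end{lemma}

\begin{proof}
Let $D=\D$, $V=V(\D,h)$ and $W=W(\D)$. Let $p=E'$ be extremal, and put $g=he^{-E}$. We may assume that $W\ge1$, that $\eta<1/12$ and, by Lemma~\ref{lem:weak}, that $p\not\equiv0$. Constants below may depend on $d$. Mollifying $\phi$ at scale $\eta$ changes $G(\phi)$ by at most $\eta W$. We may thus take $\phi$ smooth and supported in $\frac13\D$, with $C^2$-norm bounded in terms of $\eta$.

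Let $\delta(z)$ be the smaller of $1$ and the distance from $z$ to the zeros of $p$. Fix $c\in(0,1/10)$ with $(1+c)^d\le11/10$, so that $|p/p(z)-1|\le1/10$ in $D(z,c\delta(z))$. The function
\begin{equation*}
  \sigma(z)=\max\Big\{t\le c:\ t\sup_{D(z,t)}|p|\le W\Big\}
\end{equation*}
is positive and $1$-Lipschitz. Take a partition $(D_i,\chi_i)$ of $\frac13\ol\D$ at scale $\max\{c\delta,\sigma\}$. Let $t_i$ be the radius of $D_i$, and put $\lambda_i=t_i\sup_{D_i}|p|$.

Only $O(1)$ discs have $t_i=c$. For any other disc, $\lambda_i\ge W$, and $p$ has a zero $a$ within distance $t_i/c$ of $z_i$. Since $\deg p\le d$, it follows that $\lambda_i\asymp t_i\sup_{D(a,t_i)}|p|$. The last expression at least doubles when $t_i$ doubles, so $a$ and $\lambda_i$ determine $t_i$ up to a bounded factor. Hence only $O(1)$ discs have $\lambda_i$ in any given interval $[x,2x]$, and only $O(1)$ have $\lambda_i<W$. Since $\int_\D|p|\,dm\le2V$, we have $\lambda_i\lesssim V$, and there are $O(\log(2+V))$ discs in all.

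Let $K\ge3C_0$. If $\lambda_i>KW$, then $t_i=c\delta(z_i)$. After an affine change of variable, Lemma~\ref{lem:large} applies in $D_i$, with $\lambda=t_i|p(z_i)|$ and with $C_0W$ in place of $W$. Summing a geometric series gives
\begin{equation*}
  \sum_{\lambda_i>KW}G(\phi\chi_i^3)\le C(\eta,d)\big(WK^{-1/2}+\log^2(2+V)\big).
\end{equation*}
Fix $K$ so that $C(\eta,d)K^{-1/2}\le\eta$. There remain $O(\log K)$ discs. In each of them $V(D_i,h)\lesssim KW$, and $\phi\chi_i^3$ is a bounded multiple of a function in $\LL(D_i)$. Lemma~\ref{lem:weak}, used with a sufficiently small parameter, bounds their total contribution by $\eta W$ plus a constant. This proves the lemma with $3\eta$ in place of $\eta$.
\end{proof}

\subsection*{Induction on scales}
We now prove Theorem~\ref{thm:local}. Put $\alpha=\eps/2$, fix $d$ with $(d+2)\alpha>2$, and let $G_\eps(\phi)=G(\phi)-\eps\,n(\phi,f)$. Given $f$ and $D$, put $\Lambda=\log^2(2+C_0V(D,h))$. Let $M\ge0$ be the least number such that
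\begin{equation}\label{eq:best}
  G_\eps(\psi^3)\le M\Lambda\,W(D')^\alpha,\quad\psi\in\LL(D'),
\end{equation}
for $D'=D$ and for all discs $D'\subset\frac78D$. It is finite, since the left-hand side is bounded, and vanishes when $W(D')<1$. It suffices to bound $M$ in terms of $k$ and $\eps$.

Suppose that $M_l\to\infty$ for some sequence of functions and discs. Choose nearly extremal discs in \eqref{eq:best}, and map them affinely onto $\D$. We obtain $f_l$ and $\psi_l\in\LL(\D)$ such that
\begin{equation}\label{eq:near}
  G_\eps(\psi_l^3)\ge\tfrac12M_l\Lambda_lW_l^\alpha,\quad W_l=W(\D)\ge1,
\end{equation}
while \eqref{eq:best} holds in all discs contained in $\frac78\D$. Also $\log^2(2+V(\D,h_l))\le\Lambda_l$ by \eqref{eq:mono}. The left-hand side of \eqref{eq:near} is at most $W_l$, so $W_l\to\infty$ and $\Lambda_l=o(W_l)$.

Assume that $\psi_l\to\psi$ uniformly. Let $\nu$, $\ol\nu$ and $Z$ be the limits of the counting measures of the poles of $f_l$, the distinct poles of $f_l$ and the zeros of $h_l$, divided by $W_l$. By \eqref{eq:near}, and by Lemma~\ref{lem:poly} applied to $\psi_l^3\in\LL(\D)$,
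\begin{equation*}
  \eps\int\psi^3\,d\nu\le(k-1)\int\psi^3\,d\ol\nu-\int\psi^3\,dZ\le0.
\end{equation*}
Thus $\nu$ vanishes on $\Omega=\{\psi>0\}$, and then so does $Z$. In other words, $h_l$ has $o(W_l)$ zeros and poles in each compact subset of $\Omega$.

Take a partition $(D_i,\chi_i)$ of $\frac14\ol\D$ at a small constant scale $\delta$. It has $O(\delta^{-2})$ members, and $\psi_l^3=\sum(\psi_l\chi_i)^3$. If $\ol{2D_i}\not\subset\Omega$, then $\psi_l\le4\delta$ in $D_i$ for large $l$, and $\psi_l\chi_i$ is $O(\delta)$ times a function in $\LL(D_i)$. By \eqref{eq:best}, these discs together contribute to $G_\eps(\psi_l^3)$ at most
\begin{equation*}
  C\delta^{-2}\delta^3M_l\Lambda_l(C_0W_l)^\alpha.
\end{equation*}
Fix $\delta$ so that this is at most $\frac18M_l\Lambda_lW_l^\alpha$.

Now let $\ol{2D_i}\subset\Omega$. Apply \eqref{eq:dec} in $2D_i$ to $h_le^{-E_l}$, where $E_l'$ is the extremal polynomial for $W_l$. The sum has $o(W_l)$ terms, and the analytic part is $O(W_l/\delta)$ in $D_i$. Take a partition $(D_{ij},\chi_{ij})$ of $\frac14\ol{D_i}$ at a constant scale $t<\delta/4$. Approximating the analytic part by its Taylor polynomial of degree $d$ gives
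\begin{equation*}
  W(D_{ij})\le\big(C(\delta)\,t^{d+2}+o(1)\big)W_l.
\end{equation*}
Each $\psi_l\chi_i\chi_{ij}$ is a bounded multiple of a function in $\LL(D_{ij})$. By \eqref{eq:best}, the total contribution of these discs is at most
\begin{equation*}
  Ct^{-2}\big(C(\delta)\,t^{d+2}+o(1)\big)^\alpha M_l\Lambda_lW_l^\alpha.
\end{equation*}
Since $(d+2)\alpha>2$, this is at most $\frac18M_l\Lambda_lW_l^\alpha$ if first $t$ is small and then $l$ is large. The two bounds contradict \eqref{eq:near}, and Theorem~\ref{thm:local} is proved.

\section{Proofs of Theorem~\ref{thm:global} and Corollary~\ref{cor:disc}}\label{sec:pglobal}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
We may assume that $\eps<1$ and $s\le2r$. Put $h=f^{(k)}$, $T=2+T(s,h)$ and $t_0=(s-r)/(4T)$. By the first main theorem,
\begin{equation}\label{eq:count}
  n(\varrho,h)+n(\varrho,1/h)\lesssim\frac{sT}{s-\varrho},\quad r_0/2\le\varrho<s.
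\end{equation}
Hence the poles outside $X=\{r_0/2\le|z|\le r-t_0\}$ contribute $O(1+\log^+r)$ to $\ol N(r,f)$.

Take a partition $(D_i,\chi_i)$ of $X$ at scale $\tau(z)=\frac14\min\{|z|,r-|z|\}$, and let $\phi(z)=\log^+(r/|z|)$. In $D_i$ we have $\phi\asymp\phi(z_i)$ and $|\nabla\phi|\lesssim\phi(z_i)/\tau(z_i)$. Therefore $\phi\chi_i^3=C\phi(z_i)\psi_i^3$, with $\psi_i\in\LL(D_i)$ and an absolute constant $C$. Apply Theorem~\ref{thm:local} with $\eps/2$ in each disc, and sum. This gives
\begin{equation}\label{eq:sum}
\begin{split}
  (k-1)\ol N(r,f)&\le N(r,1/h)+\eps N(r,f)+O(1+\log^+r)\\
  &\quad+C\sum_i\phi(z_i)\big(1+V(D_i,h)\big)^{\eps/2}.
\end{split}
\end{equation}

There are $O(1+\log^+r)$ discs with $|z_i|<r/2$. For each of them $\phi(z_i)\lesssim1+\log^+r$, and $V(D_i,h)\lesssim T$ by \eqref{eq:count} and by \eqref{eq:cghr} with $\varrho=2|z_i|$. Their contribution to the sum is $O(T^{\eps/2}(1+\log^+r)^2)$.

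Group the other discs into layers $t<r-|z_i|\le2t$, where $t=2^{-j}r$ and $j\ge2$. A layer consists of $O(r/t)$ discs of radius comparable to $t$, and $\phi(z_i)\asymp t/r$ for each of them. These discs have bounded overlap and lie in the annulus $r-3t<|z|<r-t/2$. By \eqref{eq:count}, and by \eqref{eq:cghr} for this annulus with $\varrho=r$, we have $\sum(t/r)V(D_i,h)\lesssim T$ over the layer. By H\"older's inequality, the layer contributes $O(T^{\eps/2})$ to the sum in \eqref{eq:sum}. The number of layers is
\begin{equation*}
  O\big(\log(r/t_0)\big)=O\Big(\log\frac{es}{s-r}+\log T\Big),
\end{equation*}
and the assertion follows because $\log T\lesssim T^{\eps/2}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:disc}]
Write $J=\log\frac1{1-r}$ and $T_*(r)=2+T(r,f^{(k)})$. All estimates below hold as $r\to1^-$ outside a set $E$ with $\int_Edr/(1-r)<\infty$. By Borel's lemma \cite[Lemma~2.4]{H}, the choice $s=r+(1-r)/(eT_*(r))$ gives $T_*(s)\le2T_*(r)$. For $0<\eta<1/2$, Young's inequality gives $T_*^\eta J\le T_*^{1/2}+J^{1/(1-2\eta)}$. Hence Theorem~\ref{thm:global}, applied with a small $\eta$ in place of $\eps$, yields
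\begin{equation}\label{eq:discest}
  (k-1)\ol N(r,f)\le N\big(r,1/f^{(k)}\big)+\tfrac\eps2N(r,f)+O\big(T_*(r)^{1/2}+J^{1+\eps}\big).
\end{equation}
By the lemma on the logarithmic derivative, $T_*(r)\lesssim T(r,f^{(i)})+J$ for $0\le i<k$. The case $i=0$ proves (i).

In (ii) we may take $j=1$, replacing $f$ by $f^{(j-1)}$. Let $a_1,\dotsc,a_q\in\C$ be distinct, and let $S$ denote terms $O(\log^+T(r,f')+J)$. The usual proof of the second main theorem gives
\begin{align*}
  \sum_{i=1}^qm\Big(r,\frac1{f'-a_i}\Big)&\le m(r,1/f'')+S\\
  &\le T(r,f')+\ol N(r,f)-N(r,1/f'')+S.
\end{align*}
By \eqref{eq:discest} with $k=2$, and since $N(r,f)\le T(r,f')+O(1)$, the last expression is at most $(1+\eps)T(r,f')+O(J^{1+\eps})$. By \eqref{eq:logorder} there is $p>1$ such that $T(r,f')\gtrsim J^p$ along a sequence $r\to1^-$. The sequence can be taken outside $E$, because $T$ is increasing and $[r,(1+r)/2]\not\subset E$ for $r$ close to $1$. For $\eps<p-1$ we obtain $\sum_i\delta(a_i,f')\le1+\eps$, and (ii) follows.
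\end{proof}

\section{Proof of Theorem~\ref{thm:borel}}\label{sec:pborel}

Let $\rho$ be the order of $f$, which is also the order of each derivative. By the existence of a proximate order \cite[Chapter~2]{GO}, there are $r_l\to\infty$ such that $V_l=T(r_l,f)$ satisfies
\begin{equation}\label{eq:peak}
  \log V_l\sim\rho\log r_l,\qquad\limsup_{l\to\infty}\frac{T(tr_l,f)}{V_l}\le t^\rho,\quad t>0.
\end{equation}
Since $T(r,f^{(j)})\le(j+1)T(r,f)+O(\log r)$, the sequences $f^{(j)}(r_lz)$ are moderate in $\C$. By the first main theorem their limit functions $u_j$ are not identically $-\infty$, and each value is taken $O(V_l)$ times on each compact set. Let $Z_j$ and $A_j$ be the corresponding measures $Z[\,\cdot\,]$ and $A[\,\cdot\,]$, and let $\nu$ and $\ol\nu$ be the limit measures of the poles and the distinct poles of $f(r_lz)$. Then
\begin{equation}\label{eq:charges}
  \mu[u_j]=Z_j-\nu-j\ol\nu,\qquad\mu[u_j^+]=A_j-\nu-j\ol\nu.
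\end{equation}

As $\log r_l=o(V_l)$, the factor $r_l$ from the chain rule has no effect on the limits, and Lemma~\ref{lem:lim}(ii) gives $u_0\ge u_1\ge\dotsb$. Moreover,
\begin{equation}\label{eq:flat}
  \nabla u_j=0\quad\text{almost everywhere on }\{u_j>u_k\},\quad j<k.
\end{equation}
Indeed, this set is the union of the sets $\{u_j=u_i>u_{i+1}\}$, $j\le i<k$, and on each of them $\nabla u_j=\nabla u_i=0$ almost everywhere.

By a sector we mean an open angle with vertex at the origin, or $\C\setminus\{0\}$. From \eqref{eq:peak} we get $\int_{D(0,t)}u_j^+\,dm=O(t^{2+\rho})$ as $t\to0$. Hence
\begin{equation}\label{eq:const}
  u_j^+\text{ is not a positive constant in any sector.}
\end{equation}
By \eqref{eq:cghr}, $V(r_lD,f^{(k)})=O(V_l)$ for the dilates $r_lD=\{r_lz:z\in D\}$ of any fixed disc $D$. Apply Theorem~\ref{thm:local} in these discs, divide by $V_l$, and let $l\to\infty$ and then $\eps\to0$. For any sector $S$ and any $k\ge2$, we obtain
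\begin{equation}\label{eq:key}
  Z_k(S)=0\quad\Longrightarrow\quad\ol\nu(S)=0.
\end{equation}

Let $E_j$ be the closure of the set of points $z/|z|$, where $z\ne0$ belongs to the support of $A_j$. Every point of $E_j$ determines a Borel direction of $f^{(j)}$. Indeed, suppose that the $a$-points for three values $a$ have exponent of convergence less than $\rho$ in a sector $S$. Then their limit measures vanish in $S$ by \eqref{eq:peak}, and $A_j(S)=0$ by Lemma~\ref{lem:lim}(iii).

\begin{lemma}\label{lem:sector}
If $A_j(S)=0$ for a sector $S$, then one of the following holds in $S$:
\begin{enumerate}
\item[\rm(I)] $\nu=0$, and $u_i^+=0$ and $A_i=0$ for all $i\ge0$;
\item[\rm(II)] $u_j$ is positive and superharmonic, and $Z_j=0$.
\end{enumerate}
If {\rm(II)} holds and $\ol\nu(S)=0$, then $u_i=u_j$ and $A_i=0$ in $S$ for all $i\ge j$.
\end{lemma}

\begin{proof}
By \eqref{eq:charges}, $u_j^+$ is superharmonic in $S$, so it is either positive or identically zero. In the first case $Z_j=A_j=0$, which is (II). In the second case $\nu=0$, and $u_i^+=0$ for $i\ge j$. For $i<j$, \eqref{eq:flat} shows that $u_i^+$ is constant in $S$, and the constant is zero by \eqref{eq:const}. This is (I).

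Assume (II) and $\ol\nu(S)=0$. The function $u_j-u_{j+1}\ge0$ has charge $-Z_{j+1}$, and so is superharmonic in $S$. If it were positive, then $u_j$ would be constant by \eqref{eq:flat}, contrary to \eqref{eq:const}. Hence $u_{j+1}=u_j$ and $A_{j+1}=0$ in $S$, and induction completes the proof.
\end{proof}

No $E_j$ is empty. Otherwise Lemma~\ref{lem:sector} applies with $S=\C\setminus\{0\}$. A positive superharmonic function in this domain is constant, so (II) is excluded by \eqref{eq:const}. Thus $A_0(S)=0$. Since \eqref{eq:peak} gives $A_0(D(0,t))\le(et)^\rho$, it follows that $A_0=0$ in $\C$. Then $T(r_l,f)-T(r_l/2,f)=o(V_l)$, which contradicts \eqref{eq:peak}.

Lemma~\ref{lem:sector} and \eqref{eq:key} show that $E_2\supset E_3\supset\dotsb$. Under the hypothesis of (iii) we have $\ol\nu=0$, and the chain begins with $E_0\supset E_1\supset E_2$. This proves (iii), by compactness. For (i) and (ii) it remains to show that
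\begin{equation*}
  E_j\cap E_k\ne\emptyset,\quad j\in\{0,1\},\quad k\ge2.
\end{equation*}

Suppose that the intersection is empty. Let $I$ be a complementary arc of $E_k$ which meets $E_j$, and let $S$ be the sector over $I$. Then $A_k(S)=0$ and $A_j(S)>0$. Hence $S$ is of type (II) for the index $k$, and $\ol\nu(S)=0$ by \eqref{eq:key}. The function $w=u_j-u_k$ satisfies
\begin{equation*}
  0\le w\le u_j,\qquad\mu[w]=Z_j=A_j\quad\text{in }S.
\end{equation*}
The endpoints of $I$ lie outside $E_j$, so $A_j$ vanishes in thin subsectors of $S$ adjacent to its two sides. There $u_j\ge u_k>0$, and so $w=0$ by the last part of Lemma~\ref{lem:sector}. Extended by zero outside $S$, the function $w$ is therefore non-negative and subharmonic in $\C\setminus\{0\}$. In particular, it is locally bounded and belongs to $W^{1,2}_{\rm loc}$.

Given $c>0$, let $\Phi$ be a smooth function with $0\le\Phi\le1$, equal to $1$ on $(-\infty,c]$ and to $0$ on $[2c,\infty)$. Put $w_c=w\,\Phi(u_j)$. Then $0\le w_c\le2c$, and $\nabla w_c=\Phi(u_j)\nabla w$ by \eqref{eq:flat}. Let $\phi\ge0$ be smooth with compact support in $\C\setminus\{0\}$, and let $\delta>0$. By \eqref{eq:flat} again, the function $\xi=\phi\,\Phi(u_j)\min\{w/\delta,1\}$ has the gradient
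\begin{equation*}
  \nabla\xi=\Phi(u_j)\Big(\min\{w/\delta,1\}\nabla\phi+\delta^{-1}\phi\,\mathbf 1_{\{w<\delta\}}\nabla w\Big)\in L^2.
\end{equation*}
Since $w$ is subharmonic and $\xi\ge0$, we have $\int\nabla w\cdot\nabla\xi\,dm\le0$. The second term of $\nabla\xi$ makes a non-negative contribution. Dropping it and letting $\delta\to0$, we obtain $\int\nabla w_c\cdot\nabla\phi\,dm\le0$.

Thus $w_c$ is a bounded subharmonic function in $\C\setminus\{0\}$, and hence constant. It vanishes near the sides of $S$, so $w_c=0$. Letting $c\to\infty$ gives $w=0$, and therefore $A_j(S)=0$. This contradiction completes the proof of Theorem~\ref{thm:borel}.

\end{document}
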